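# The sharp Helgason–Johnson bound in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simple real Lie algebra of real rank at least two, we show that the real Langlands parameters of the nontrivial irreducible unitary representations of the corresponding linear groups have a greatest element in the dominance order, and we compute it. This gives the optimal Helgason–Johnson bound and the optimal uniform decay of matrix coefficients. The main tool is an inequality between the exponents of a unitary representation and the wave front sets of its inducing data. No computer calculation is used.

## 1. Introduction

Let $G$ be a connected Lie group with finite center and simple Lie algebra $\mathfrak g$. Complex groups are viewed as real groups. Fix an Iwasawa decomposition with maximal compact subgroup $K$ and split part $\mathfrak a$. The restricted roots $\gamma$ have multiplicities $m_\gamma$, and $\rho=\frac12\sum_{\gamma>0}m_\gamma\gamma$. We write $\alpha_i$ and $\omega_i$ for the simple roots and fundamental weights, in Bourbaki's numbering and coordinates. We write $\lambda\le\lambda'$ if $\lambda'-\lambda\in\sum_i\mathbb R_{\ge0}\alpha_i$.

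For an irreducible representation $\pi$, let $\nu(\pi)\in\mathfrak a^*$ be the real part of its continuous Langlands parameter, taken dominant. The Helgason–Johnson bound says that $\nu(\pi)\le\rho$ if $\pi$ is unitary [HJ; BW, Ch. IV].

### Previous results

Using the Dirac inequality, Dong [Do] obtained better bounds for $\|\nu(\pi)\|$ when $G$ is exceptional and $\pi$ is infinite-dimensional and unitary. His conjecture on non-decreasable $K$-types was proved in [DDX]. In 2026 Ying and Dong obtained such bounds for $Sp(p,q)$ [YD1], and for $\mathfrak{so}(p,q)$ with $p+q$ odd and $p,q\ge4$ [YD2], without determining the optimal constants. For integral infinitesimal character, finer statements are known for some individual groups, for example [DD].

A second line of work concerns matrix coefficients. Li [Li], Li–Zhu [LZ] and Loke–Savin [LS] studied the best uniform $L^p$ exponent. Oh [Oh] proved pointwise bounds using strongly orthogonal roots. These are optimal for $SL_n$ and $Sp_{2n}$ over $\mathbb R$ and $\mathbb C$, but not in general.

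### Results

Define $\delta\in\mathfrak a^*$ by the following table, where $c^k$ means $k$ entries equal to $c$. In types $A,D,E,G$, the number $m$ is the common multiplicity. In types $C$ and $BC$ it is the multiplicity of $e_i\pm e_j$, and $\rho_n$ is the last coordinate of $\rho$. The algebras $\mathfrak{so}(p,2)$ and $\mathfrak{so}(5,\mathbb C)$ are always regarded as having type $B_2$.

| Restricted roots | $\mathfrak g$ | $\delta$ |
|---|---|---|
| $A_{n-1}$, $n\ge3$ | all | $\frac m2\big(1^{\lfloor n/2\rfloor},0^{\,n-2\lfloor n/2\rfloor},(-1)^{\lfloor n/2\rfloor}\big)$ |
| $B_n$ | $\mathfrak{so}(n+k,n)$, $k=1,2$ | $(1^{n-1},0)$ |
| | $\mathfrak{so}(n+k,n)$, $k\ge3$ | $(1^n)$ |
| | $\mathfrak{so}(2n+1,\mathbb C)$ | $(2^{n-2},1,0)$ |
| $C_n$, $BC_n$ | $\mathfrak{sp}(2n,\mathbb R)$ | $(1^n)$ |
| | all others | $\big((\frac m2)^{n-1},\min(\frac m2,\rho_n)\big)$ |
| $D_n$ ($n\ge4$), $E_n$ | all | $m\omega_b$, with $b$ the branch node |
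| $F_4$ | $F_{4(4)}$, $E_{6(2)}$ | $(2,1,1,0)$ |
| | $E_{7(-5)}$ | $(3,1,\frac32,\frac12)$ |
| | $E_{8(-24)}$ | $(5,1,\frac52,\frac32)$ |
| | $F_4(\mathbb C)$ | $(3,2,1,0)$ |
| $G_2$ | all | $\frac{2m}3\omega_2$ |

Put $\nu_{\mathfrak g}=\rho-\delta$. This vector is dominant.

**Theorem 1.** *Let $G$ be linear and of real rank at least two.*

*(a) Every nontrivial irreducible unitary representation $\pi$ of $G$ satisfies $\nu(\pi)\le\nu_{\mathfrak g}$.*

*(b) Equality holds for some such representation of the real form with simply connected complexification.*

Thus $\nu(\pi)$ lies in the convex hull of the Weyl orbit of $\nu_{\mathfrak g}$. For dominant $\nu\le\nu_{\mathfrak g}$ we have
$$\|\nu_{\mathfrak g}\|^2-\|\nu\|^2\ge\|\nu_{\mathfrak g}-\nu\|^2. \tag{1}$$
So $\|\nu_{\mathfrak g}\|$ is the optimal norm bound, and it is attained only when $\nu(\pi)=\nu_{\mathfrak g}$.

In the normalization of [Do], the bounds for $\|\nu\|^2$ improve as follows.

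| | $G_2(\mathbb C)$ | $E_6(\mathbb C)$ | $E_7(\mathbb C)$ | $E_8(\mathbb C)$ | $G_{2(2)}$ | $F_{4(4)}$ | $E_{6(-26)}$ | $E_{6(-14)}$ | $E_{7(-25)}$ |
|---|---|---|---|---|---|---|---|---|---|
| [Do] | 26 | 170 | 464 | 1522 | 51/8 | 39/2 | 37 | 73 | 371/2 |
| optimal | 56/3 | 168 | 462 | 1520 | 14/3 | 15 | 16 | 34 | 97 |

The last two bounds of [Do] also cover the trivial representation. Its other higher rank constants are optimal, and so is the constant of [YD2]. For $Sp(p,q)$ with $2\le p\le q$, the optimal constant is $(4p^3+12pq(q-1)-p)/6$. This improves [YD1] when $q\le p+1$ and shows that their bound is attained otherwise. In all cases Theorem 1 replaces a ball by a strictly smaller polytope.

Where the unitary dual has been classified, as for $GL_n$, the complex classical groups and $G_2$, Theorem 1 could also be extracted from the classification. Our upper bound uses no higher rank classification. We do not treat real rank one, where the unitary duals are known. Nonlinear covers are treated in §7.

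**Corollary 2.** *Let $G$ be as in Theorem 1, and let $\pi$ be any unitary representation without nonzero invariant vectors. For $K$-finite unit vectors $v,w$,*
$$|\langle\pi(g)v,w\rangle|\le(\dim\langle Kv\rangle\,\dim\langle Kw\rangle)^{1/2}\,\phi_{\nu_{\mathfrak g}}(g),$$
*where $\phi_\lambda$ is the spherical function. For the group in Theorem 1(b), $\nu_{\mathfrak g}$ is the least dominant parameter with this property.*

So $\delta$ is the optimal decay exponent. For $E_{8(8)}$ it has squared length $30$, whereas Oh's exponent has squared length at most $4$.

The main new tool is Theorem 3 below. It is reminiscent of Bernstein's inequalities for $p$-adic $GL_n$ [Be]. Its proof borrows the ideas of microlocalized vectors [NV] and of semiclassical proofs of spectral gaps [Dy]. Section 4 combines the oscillator method of Howe and [Li, LZ] with a parity argument like that in [JLS].

## 2. Standard facts

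We work with Casselman–Wallach (CW) representations, that is, smooth admissible Fréchet representations of moderate growth and finite length. Maps of their Harish-Chandra modules extend continuously [Wa, Ch. 11]. Induction is normalized. We use the following facts.

**(F1)** An irreducible $\pi$ is a quotient of a minimal principal series $I(\epsilon,\mu)$, $\mu\in\mathfrak a_{\mathbb C}^*$, such that $\operatorname{Re}\mu-\nu(\pi)$ is in the span of the simple roots orthogonal to $\nu(\pi)$. This follows from the Langlands classification and Casselman's embedding theorem, applied to the dual of the tempered datum.

**(F2)** The $K$-finite coefficients of $\pi$ are $O(\phi_{\nu(\pi)})$, and $\nu(\pi)$ is the least dominant parameter with this property. For dominant $\lambda$, the function $\phi_\lambda(\exp H)$ equals $e^{(\lambda-\rho)(H)}$ up to polynomial factors on the closed positive chamber [Kn, Ch. VII–VIII; Co].

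**(F3)** Let $L$ be a Levi subgroup, and identify $\mathfrak l^*$ with $\mathfrak l$ by the Killing form $B$ of $\mathfrak g$. For a nonzero CW representation $E$ of $L$, let $\mathrm{WF}(E)$ consist of $0$ and the wave front sets at the identity of the characters of its irreducible $L^0$-subquotients. This is a closed $\operatorname{Ad}(L^0)$-invariant cone of nilpotent elements of $[\mathfrak l,\mathfrak l]$. It contains the asymptotic support of each such subquotient. Asymptotic supports are nonzero for infinite-dimensional representations, and multiply under outer tensor products [BV, Ro].

### The open cell

Let $P=LN$ be a standard parabolic subgroup with opposite radical $\bar N$. Let $\mathfrak a_L\subset\mathfrak a$ be the split center of $\mathfrak l$, and $\mathfrak a_L^+$ its closed positive cone. Let $(\sigma,E)$ be a CW representation of $L$ on which $\mathfrak a_L$ acts by a linear form $\lambda$. Let
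$$T:\operatorname{Ind}_P^G\sigma\to\mathcal H$$
be a nonzero continuous $G$-map into a unitary representation $(\pi,\mathcal H)$.

For $\varphi\in C_c^\infty(\bar N)$ and $u\in E$, there is a section supported in $\bar NP$ that equals $\varphi\otimes u$ on $\bar N$. Call its image $T(\varphi,u)$. For $y\in\bar N$ and $l\in L$,
$$\begin{aligned}\pi(y)T(\varphi,u)&=T(\varphi(y^{-1}\,\cdot\,),u),\\ \pi(l)T(\varphi,u)&=|\det\operatorname{Ad}(l)|_{\mathfrak n}|^{1/2}\,T(\varphi(l^{-1}\cdot l),\sigma(l)u).\end{aligned}\tag{2}$$
The subspace $E_0=\{u: T(\varphi,u)=0\text{ for all }\varphi\}$ is closed and $L$-invariant. It is proper, because translates of these sections span a dense subspace. Put $E_T=E/E_0$.

For $H$ in the interior of $\mathfrak a_L^+$, put $a_t=\exp tH$ and $D_t(y)=a_tya_t^{-1}$. The automorphisms $D_t$ contract $\bar N$ as $t\to\infty$.

Suppose that $\pi$ is irreducible. By the Casselman–Wallach theorem, the adjoint of $T$ sends $w\in\mathcal H^\infty$ to a smooth section of the Hermitian dual bundle. Pairing its value at the identity with $u$ gives a continuous sesquilinear form $\ell(u,w)$. This form is invariant under unipotent elements of $L$, and
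$$\langle T(\varphi,u),w\rangle=\int_{\bar N}\varphi(y)\,\ell(u,\pi(y)^{-1}w)\,dy .$$
In particular $\ell(u,\cdot)\neq0$ for $u\notin E_0$. If $\int\varphi=1$, then (2) and a change of variable give
$$\lim_{t\to\infty}e^{t(\rho-\lambda)(H)}\langle\pi(a_t)T(\varphi,u),w\rangle=\ell(u,w).\tag{3}$$

## 3. The wave front inequality

**Theorem 3.** *For every $f\in\mathrm{WF}(E_T)$ and $H\in\mathfrak a_L^+$,*
$$\operatorname{Re}\lambda(H)\le\tfrac12\operatorname{tr}(\operatorname{ad}H\mid\mathfrak n^f),$$
*where $\mathfrak n^f$ is the centralizer of $f$ in $\mathfrak n$.*

The case $f=0$ gives the Helgason–Johnson bound. The representation $\sigma$ need not be unitary, so we first construct approximate eigenvectors for a general norm.

**Lemma 4.** *Let $(\sigma,E)$ be a nonzero CW representation of $L$. Let $|\cdot|$ be a continuous norm on $E$ for which the operator norms $\|\sigma(l)\|$ are locally bounded. If $f\in\mathrm{WF}(E)$, there are $h_n\to0^+$ and $u_n\in E$ with $|u_n|=1$ such that*
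$$|(h_n\sigma(Z)-iB(f,Z))u_n|\to0\qquad(Z\in\mathfrak l).$$

*Proof.* For $f=0$ take a constant sequence $u_n$. Suppose that $f\ne0$ and that the conclusion fails. Fix a basis $Z_a$ of $\mathfrak l$. For small $h$ and all $\eta$ in a neighborhood $\Omega$ of $f$, we then have
$$|u|\le C\sum_a|(h\sigma(Z_a)-iB(\eta,Z_a))u|\qquad(u\in E).\tag{4}$$

For $\psi\in C_c^\infty(\mathfrak l)$ put
$$A_{\eta,h}(\psi)=\int_{\mathfrak l}\psi(Y/\sqrt h)\,e^{-iB(\eta,Y)/h}\,\sigma(\exp Y)\,dY.$$
In exponential coordinates, the right invariant vector field of $Z_a$ is $Z_a+O(|Y|)$. Integration by parts therefore gives
$$(h\sigma(Z_a)-iB(\eta,Z_a))A_{\eta,h}(\psi)=\sqrt h\,A_{\eta,h}(\psi_a),$$
where $\psi_a$ stays in a bounded subset of $C_c^\infty(\mathfrak l)$ if $\psi$ does, uniformly in $h$ and $\eta$. Iterating (4) yields $\|A_{\eta,h}(\psi)\|=O(h^\infty)$, uniformly for $\eta\in\Omega$ and for $\psi$ in bounded sets.

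Now let $F(l)=\chi(l)e^{-iB(\eta,\log l)/h}$, where $\chi$ is supported close to the identity and $\eta$ is close to $f$. Fix $\psi_0\in C_c^\infty(\mathfrak l)$ of integral one. Invariance of Haar measure gives
$$\sigma(F)=h^{-\dim L/2}\int_L\sigma(l)\int_{\mathfrak l}\psi_0(Y/\sqrt h)F(l\exp Y)\,\sigma(\exp Y)\,dY\,dl.$$
Here
$$B(\eta,\log(l\exp Y))=B(\eta,\log l)+B(\eta_l,Y)+O(|Y|^2)$$
with $\eta_l\in\Omega$. So the inner integral is $A_{\eta_l,h}(\psi)$ with $\psi$ in a bounded set. Thus $\|\sigma(F)\|=O(h^\infty)$. The same holds for each derivative of $F$, which is a sum of functions of the same form times powers of $h^{-1}$.

Let $\Theta$ be the character of an irreducible $L^0$-subquotient. For a type $\tau$ of $K\cap L^0$, let $P_\tau$ be the isotypic projection. The eigenvalues of $P_\tau\sigma(F)P_\tau$ on a subquotient are among those on $P_\tau E$. Hence
$$|\Theta(F)|\le\sum_\tau\dim(P_\tau E)\,\|P_\tau\sigma(F)P_\tau\|.$$
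Both $\dim P_\tau E$ and $\|P_\tau\|$ are $O((\dim\tau)^2)$. Applying a high power of the Casimir operator of $K\cap L^0$ to $F$ shows that the sum is $O(h^\infty)$, uniformly for $\eta$ near $f$. Therefore $f\notin\mathrm{WF}(E)$, a contradiction. ∎

*Proof of Theorem 3.* By continuity we may take $H$ in the interior of $\mathfrak a_L^+$. Put
$$s=\operatorname{Re}\lambda(H),\qquad r=\rho(H),\qquad\kappa=\operatorname{tr}(\operatorname{ad}H\mid\mathfrak n^f),$$
and suppose that $s>\kappa/2$.

Use exponential coordinates on $\bar N$, with a Euclidean norm for which $\operatorname{ad}H$ is symmetric. Then $D_t$ is linear, of norm at most $e^{-ct}$ for some $c>0$. It multiplies Haar measure on $\bar N$ by $e^{-2rt}$. The Killing form shows that $\operatorname{ad}f$ has kernels of equal dimension on opposite eigenspaces of $\operatorname{ad}H$. Hence $D_t$ multiplies Haar measure on the stabilizer $\bar N^f$ by $e^{-\kappa t}$. All constants $C$ below are independent of $t\ge0$.

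*Step 1: a norm.* Let $U\subset\bar N$ be the open unit ball. Choose an integer $k>r/c$ so large that
$$|u|=\sup\{\|T(\varphi,u)\|:\varphi\in C_c^\infty(U),\ \|\varphi\|_{C^k}\le1\}$$
is a continuous seminorm on $E$. By (2) and a partition of unity, $\|T(\varphi,u)\|\le C\|\varphi\|_{C^k}|u|$ for $\varphi$ supported in any fixed compact set. So the kernel of $|\cdot|$ is $E_0$, and by (2) the action of $L$ is locally bounded. Apply Lemma 4 to $E_T$ to obtain $h_n$ and $u_n$.

*Step 2: orthogonality.* Along a fixed free ultrafilter, define
$$Q(\varphi,\psi)=\lim_n\langle T(\varphi,u_n),T(\psi,u_n)\rangle,\qquad Q(\varphi)=Q(\varphi,\varphi).$$
This form is positive semidefinite, and is $C^k$-continuous on functions with fixed compact support.

Put $\Phi(y)=\operatorname{Ad}(y)f$. To compute the action of $X\in\mathfrak g$ on a section at $y\in\bar N$, decompose $\operatorname{Ad}(y^{-1})X$ in $\bar{\mathfrak n}\oplus\mathfrak l\oplus\mathfrak n$. The first component differentiates $\varphi$. The second acts through $\sigma$ plus a scalar. The third acts by zero. Consequently
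$$h_n\pi(X)T(\varphi,u_n)=i\,T(B(\Phi,X)\varphi,u_n)+o(1).$$
Since $\pi(X)$ is skew-symmetric, multiplication by $B(\Phi,X)$ is symmetric for $Q$. By polynomial approximation in $C^k$, so is multiplication by $g\circ\Phi$ for every real $g\in C^\infty(\mathfrak g)$.

Suppose that $\psi_1,\dots,\psi_N$ are test functions and that every coset $y\bar N^f$ meets at most $M$ of their supports. We claim that
$$Q\Big(\sum_i\psi_i\Big)\le M\sum_iQ(\psi_i).\tag{5}$$
The compact sets $\Phi(\operatorname{supp}\psi_i)$ have overlap at most $M$. Choose smooth functions $0\le g_i\le1$, equal to one on these sets, whose supports still have overlap at most $M$. Pull them back by $\Phi$, and put $\Psi=\sum\psi_i$. For each $\varepsilon>0$, the function $M+\varepsilon-\sum g_i^2$ is the square of a smooth function of $\Phi$. Hence $\sum Q(g_i\Psi)\le MQ(\Psi)$. Therefore
$$Q(\Psi)=\sum_iQ(\psi_i,g_i\Psi)\le\Big(\sum_iQ(\psi_i)\Big)^{1/2}\big(MQ(\Psi)\big)^{1/2},$$
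which proves (5).

*Step 3: small pieces.* Take a maximal $\varepsilon$-separated set $\Gamma\subset\bar N$ for a left invariant metric, with $\varepsilon$ small. There are functions $\theta_z\in C_c^\infty(U)$, $z\in\Gamma$, uniformly bounded in $C^k$, with $\sum_z\theta_z(z^{-1}y)=1$. For $\psi\in C_c^\infty(U)$ put $\psi^z(y)=\psi(z^{-1}D_t^{-1}y)$. This function is supported in $U_z=D_t(z\overline U)$, and (2) gives
$$\|T(\psi^z,u)\|=e^{-(s+r)t}\|T(\psi,u)\|.\tag{6}$$
Let $\Gamma_t$ be the set of $z$ for which $U_z$ meets $\overline U$. These $U_z$ lie in a fixed compact set, and a volume count gives $\#\Gamma_t\le Ce^{2rt}$.

Each coset $y\bar N^f$ meets at most $Ce^{\kappa t}$ of these sets. Indeed, we may take $y$ in one of them. If $U_z$ meets $y\bar N^f$, then
$$z\in D_t^{-1}(y)\,D_t^{-1}(V)\,\overline U$$
for a fixed compact set $V\subset\bar N^f$. By a volume count in $\bar N^f$, the set $D_t^{-1}(V)$ is covered by $Ce^{\kappa t}$ left translates of $\overline U$. Each left translate of $\overline U\,\overline U$ contains boundedly many points of $\Gamma$. This proves the count.

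*Step 4: conclusion.* Let $\varphi\in C_c^\infty(U)$ with $\|\varphi\|_{C^k}\le1$. Then
$$\varphi=\sum_{z\in\Gamma_t}(\theta_z\varphi_z)^z,\qquad\varphi_z(y)=\varphi(D_t(z)D_t(y)).$$
On $U$, the derivatives of $\varphi_z$ of order $j\le k$ are $O(e^{-cjt})$. Let $p_z$ be its Taylor polynomial of degree $k-1$ at the identity. The coefficients of $p_z$ are bounded, and $\|\theta_z(\varphi_z-p_z)\|_{C^k}\le Ce^{-ckt}$.

Put $\Psi=\sum_z(\theta_zp_z)^z$. By (6) and the triangle inequality,
$$\|T(\varphi-\Psi,u_n)\|\le Ce^{(r-s-ck)t}.$$
By (5), (6) and Step 3,
$$Q(\Psi)\le Ce^{\kappa t}e^{2rt}e^{-2(s+r)t}=Ce^{(\kappa-2s)t}.$$
For fixed $t$, all the functions $\Psi$ lie in a bounded subset of one finite-dimensional space. So the limit defining $Q(\Psi)$ is uniform in $\varphi$. Taking the supremum over $\varphi$ and then the limit in $n$, and using $|u_n|=1$, we obtain
$$1\le Ce^{(r-s-ck)t}+Ce^{(\kappa/2-s)t}.$$
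This is false for large $t$. ∎

## 4. Inequalities attached to simple roots

From now on $G$ has real rank at least two, and $\pi$ is nontrivial, irreducible and unitary. Choose $T:I(\epsilon,\mu)\to\pi$ as in (F1), and put
$$x=\rho-\operatorname{Re}\mu.$$
Let $L_j$ be the standard Levi subgroup with the single simple root $\alpha_j$. By induction in stages, $I(\epsilon,\mu)$ is induced from a principal series of $L_j$. Let $E_j$ be its quotient $E_T$ from §2, and put
$$S=\{j:\dim E_j=\infty\}.$$
Let $\beta_j$ be $2\alpha_j$ if this is a root, and $\alpha_j$ otherwise. Define
$$d_j(H)=\frac14\sum_{\gamma:\ \langle\gamma,\beta_j^\vee\rangle>0}m_\gamma\,\min(2,\langle\gamma,\beta_j^\vee\rangle)\,|\gamma(H)|,\tag{7}$$
where $\gamma$ runs over roots of both signs.

**Proposition 5.**

*(a) If $j\in S$, then $x(H)\ge d_j(H)$ for all $H\in\mathfrak a_{L_j}^+$.*

*(b) If $j\notin S$, then $(x,\alpha_j)\le0$.*

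*(c) The set $S$ is nonempty.*

*Proof.* (a) By (F3), $\mathrm{WF}(E_j)$ contains a nonzero element of the unique noncompact simple ideal of $\mathfrak l_j$. Its conjugates span that ideal, so one of them has a nonzero component $f\in\mathfrak g_{\beta_j}$. Apply $e^{-2t}\operatorname{Ad}(\exp t\beta_j^\vee)$ and let $t\to\infty$. This shows that $f\in\mathrm{WF}(E_j)$.

The element $f$ lies in an $\mathfrak{sl}_2$-triple with neutral element $\beta_j^\vee$. On each eigenspace of $\operatorname{ad}H$, the dimension of $\ker\operatorname{ad}f$ is the multiplicity of the weight $0$ plus half the total multiplicity of the weights $\pm1$. Thus
$$\rho(H)-\tfrac12\operatorname{tr}(\operatorname{ad}H\mid\mathfrak n^f)=d_j(H),$$
and Theorem 3 applies.

(b) The principal series of $L_j$ has a nonzero finite-dimensional quotient. By Frobenius reciprocity for its dual, $\mu-\rho_{L_j}$ is a highest restricted weight. Now use $(\rho_{L_j},\alpha_j)=(\rho,\alpha_j)$.

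(c) Theorem 3 for the minimal parabolic gives $x\ge0$. If $S$ is empty, then (b) gives $(x,x)\le0$, so $x=0$. By (3), some matrix coefficient does not vanish at infinity. This contradicts the Howe–Moore theorem [HM]. ∎

For four families we need a correction that uses linearity.

**Proposition 6.** *Suppose that $G$ is linear, that the root system is reduced, and that long roots have multiplicity one. Let $j\in S$ with $\beta=\alpha_j$ long. Let $\gamma_1,\dots,\gamma_p$ be long roots, orthogonal to each other and to $\beta$. Suppose that each number*
$$n_i=\sum\{m_\gamma:\langle\gamma,\beta^\vee\rangle=\langle\gamma,\gamma_i^\vee\rangle=1\}$$
*is odd. Then*
$$x(H)\ge d_j(H)+\tfrac14\sum_i|\gamma_i(H)|\qquad(H\in\mathfrak a_{L_j}^+).$$

*Proof.* We may take $H$ in the interior of the cone. Fix $0\ne X\in\mathfrak g_\beta$ and put $Z=-i\pi(X)$. Call a smooth vector *localized* if its $Z$-spectrum is a compact subset of $\mathbb R\setminus\{0\}$.

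*Reduction to localized vectors.* For a function $g$ on $\mathbb R$ with $\hat g\in C_c^\infty(\mathbb R\setminus\{0\})$, consider the operator $\sigma(g)=\int g(t)\sigma(\exp tX)\,dt$ on $E_j$. Some such operator is nonzero. To see this, note that $\|\sigma(\exp tX)\|=O((1+|t|)^N)$ for the norm of Step 1, as for any Banach representation of a reductive group. If all $\sigma(g)$ vanished, every orbit $t\mapsto\sigma(\exp tX)u$ would be a polynomial of degree at most $N$. Then $X^{N+1}$ would annihilate $E_j$. The noncompact simple ideal of $\mathfrak l_j$ is $\mathfrak{sl}(2,\mathbb R)$, so $E_j$ would be finite-dimensional.

Since $\ell(\sigma(g)u,w)=\ell(u,\pi(g)^*w)$, the limit (3) is nonzero for some localized $w$. Since $a_t$ commutes with $X$, we may also replace $T(\varphi,u)$ in (3) by a localized vector. It therefore suffices to prove, for localized $v,w$ and $\varepsilon>0$, that
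$$|\langle\pi(a_t)v,w\rangle|\le C\exp\Big(-t\Big(d_j(H)+\tfrac14\sum_i|\gamma_i(H)|-\varepsilon\Big)\Big).\tag{8}$$
We may work in the spectral subspace $\mathcal H'$ of $Z$ for a compact interval not containing $0$.

*Factorization.* Put $W=\bigoplus_{\langle\gamma,\beta^\vee\rangle=1}\mathfrak g_\gamma$. Then $W\oplus\mathbb RX$ is a Heisenberg algebra. By linearity, the roots $\gamma_i$ give commuting homomorphisms $SL(2,\mathbb R)\to G$. They commute with $H'=H-\frac12\sum\gamma_i(H)\gamma_i^\vee$. The resulting group $J=SL(2,\mathbb R)^p\times\exp\mathbb RH'$ fixes $X$ and preserves $W$.

On $\mathcal H'$, the operators $|Z|^{-1/2}\pi(Y)$, $Y\in W$, generate a Heisenberg representation with a fixed central character. By the Stone–von Neumann theorem,
$$\mathcal H'=L^2(\mathbb R^{\dim W/2})\otimes\mathcal M,\qquad\pi|_J=\omega\otimes\tau.$$
Here $\omega$ is the oscillator representation, and $\tau$ is a unitary representation of $Mp(2,\mathbb R)^p\times\mathbb R$. Under the $i$-th factor, $W$ is a sum of $n_i$ standard representations and a trivial part. Since $n_i$ is odd, $\omega$ is genuine on this factor, and hence so is $\tau$.

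*Decay of $\tau$.* The $K$-finite coefficients of a genuine irreducible unitary representation of $Mp(2,\mathbb R)$ lie in $L^{4+\varepsilon}$, because the genuine complementary series ends at the even oscillator representation. Its tensor square is therefore a tempered representation of $SL(2,\mathbb R)$. By [CHH], coefficients between unit weight vectors are bounded by $\phi_0^{1/2}$. Decompose $\tau$ into irreducibles. It follows that its coefficients at $a_t$, between unit weight vectors for the compact torus, are uniformly
$$O\big(e^{-t(\frac14\sum|\gamma_i(H)|-\varepsilon)}\big).$$

*Decay of $\omega$.* Choose a polarization in which $\omega(a_t)$ is the unitary dilation with factors $e^{tc_1},e^{tc_2},\dots$, where all $c_i\ge0$. By (7), $\frac12\sum c_i=d_j(H)$. Thus
$$|\langle\omega(a_t)e,e'\rangle|\le e^{-td_j(H)}\|e\|_1\|e'\|_\infty.$$
For Hermite functions $e,e'$, these norms grow at most polynomially with the degree.

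*Summation.* The smooth vectors in $\mathcal H'$ for $J\ltimes\exp(W\oplus\mathbb RX)$ are stable under $|Z|^{-1/2}\pi(Y)$. They are therefore stable under $d\omega$, which is quadratic in these operators, and under $d\tau=d\pi-d\omega$. So the expansions of $v$ and $w$ in Hermite functions and torus weights of $\tau$ have rapidly decreasing components. Summing the products of the two estimates proves (8). ∎

## 5. Proof of Theorem 1(a)

Let $H_i$ be a positive multiple of the $i$-th fundamental coweight. Then $\xi\le x$ if and only if $\xi(H_i)\le x(H_i)$ for all $i$.

**Lemma 7.** *Suppose that $x(H_i)\ge\xi(H_i)$ whenever $S$ contains an index other than $i$. If $S=\{j\}$, suppose also that some component $\mathcal C$ of the Dynkin diagram minus $j$ has $(\xi,\alpha_k)\ge0$ for all $k\in\mathcal C$. Then $x\ge\xi$.*

The second hypothesis is automatic if $\xi$ is dominant.

*Proof.* As $S$ is nonempty, only the case $S=\{j\}$ needs an argument. Write $x-\xi=\sum y_i\alpha_i$, so that $y_i\ge0$ for $i\neq j$. Suppose that $y_j<0$, and put $y'=\sum_{k\in\mathcal C}y_k\alpha_k$. For $k\in\mathcal C$, Proposition 5(b) gives
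$$0\ge(x-\xi,\alpha_k)=(y',\alpha_k)+y_j(\alpha_j,\alpha_k)\ge(y',\alpha_k).$$
Hence $(y',y')\le0$, so $y'=0$. But the last inequality is strict when $k$ is adjacent to $j$, a contradiction. ∎

We now prove $x\ge\delta$ by computing $d_j(H_i)$ for $i\ne j$ from (7). In types $A,B,C,BC$ we take $H_i=(1^i,0^{n-i})$, modulo constants in type $A$.

**Type $A_{n-1}$.** We have $d_j(H_i)=mi/2$ for $i<j$, and $d_j(H_i)=m(n-i)/2$ for $i>j$. Since $\delta$ is dominant and $\delta(H_i)=\frac m2\min(i,n-i)$, Lemma 7 applies.

**Type $B_n$.** Let $a$ and $b$ be the long and short multiplicities. Then
$$d_j(H_i)=ai\quad(i<j),\qquad d_j(H_i)=c:=a(n-2)+b/2\quad(i>j).$$
If $a=1$ and $b$ is odd, apply Proposition 6 for $j<n$ with $\gamma_1=e_j+e_{j+1}$. Here $n_1=2(n-2)+b$ is odd, and the effect is to increase $c$ by $\frac12$. With this adjustment, $\delta(H_i)=\min(ai,c)$ in every case. As $\delta$ is dominant, Lemma 7 applies.

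**Types $C_n$ and $BC_n$.** Let $l$ and $s$ be the multiplicities of $2e_i$ and $e_i$, so that $\rho_n=l+s/2$. Then $d_n(H_i)=mi/2$, and for $j<n$,
$$d_j(H_i)=mi\quad(i<j),\qquad d_j(H_i)=m(n-2)+2l+s/2\quad(i>j).$$
For $n\ge3$, the last number is at least $(n-1)m/2+\rho_n$. For $n=2$ it is at least $m$, as one checks for the four families $\mathfrak{su}(p,2)$, $\mathfrak{sp}(p,2)$, $\mathfrak{so}^*(10)$ and $E_{6(-14)}$. Their triples $(m,l,s)$ are
$$(2,1,2p-4),\quad(4,3,4p-8),\quad(4,1,4),\quad(6,1,8).$$
So $d_j(H_i)\ge\delta(H_i)$ unless $\mathfrak g=\mathfrak{sp}(2n,\mathbb R)$.

For that algebra the values with $j<n$ are $i$ and $n$. For $j=n$, apply Proposition 6 with $\gamma_k=2e_k$, $k<n$, for which $n_k=1$. This raises $i/2$ to $i$. In all cases $\delta$ is dominant, and Lemma 7 applies.

**Types $D$ and $E$.** Normalize $(\alpha_i,\alpha_i)=2$ and put
$$c(u,v,w)=\sum_{\gamma>0}(\gamma,u)(\gamma,v)(\gamma,w),\qquad c_{ijk}=c(\alpha_i,\alpha_j,\alpha_k).$$
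Then $d_j(H_i)=\frac m4c(\alpha_j,\alpha_j,H_i)$ for $i\ne j$. The reflection in $\alpha_j$ permutes the other positive roots. So $c_{jjj}=8$, and $c(\alpha_j,u,v)=0$ whenever $u,v\perp\alpha_j$. This has three consequences.

* If $i\neq j$ are not adjacent, then $c_{jji}=0$.
* If $i,j$ are adjacent, then $u=v=\alpha_i+\alpha_j/2$ gives $c_{iij}+c_{jji}=-2$.
* If $i,k$ are distinct neighbors of $j$, then $c(\alpha_i,\alpha_k,\alpha_j+\alpha_i/2)=0$ gives $c_{ijk}=0$. Taking $u=\alpha_i+\alpha_j/2$ and $v=\alpha_k+\alpha_j/2$ now gives $c_{jji}+c_{jjk}=-4$.

The branch node $b$ has three neighbors, so $c_{bbi}=-2$ for each of them. Relabel any leg as $0=b,1,2,\dots$. Induction gives $c_{r,r,r-1}=2r-2$ and $c_{r,r,r+1}=-2r-2$. Therefore $c(\alpha_b,\alpha_b,\cdot)=2\alpha_b+4\omega_b$, and for $r\ge1$,
$$\begin{aligned}c(\alpha_r,\alpha_r,\cdot)&=(2r+2)\alpha_r+4\big(r\omega_{r-1}-(r-1)\omega_r\big)\\&=(2r+2)\alpha_r+4\Big(\omega_b+\sum_{0<k<r}k\alpha_k\Big).\end{aligned}$$
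Hence $d_j(H_i)\ge m\omega_b(H_i)$, and Lemma 7 applies.

**Type $G_2$.** Use the fundamental coweights. Then $d_1(H_2)=3m/2$ and $d_2(H_1)=2m$. The vector $\delta=m(2\alpha_1+\frac43\alpha_2)$ is dominant, and Lemma 7 applies.

**Type $F_4$.** Let $a$ and $b$ be the long and short multiplicities. For dominant $H=(t_1,t_2,t_3,t_4)$ on the relevant wall, (7) gives the following values.

| $j$ | $d_j(H)$ | $H_1=(1,1,0,0)$ | $H_2=(2,1,1,0)$ | $H_3=(3,1,1,1)$ | $H_4=(2,0,0,0)$ |
|---|---|---|---|---|---|
| 1 | $(a+\frac b2)(t_1+t_2)$ | – | $3a+\frac{3b}2$ | $4a+2b$ | $2a+b$ |
| 2 | $a(t_1+t_2)+\frac b2(t_1+t_3)$ | $2a+\frac b2$ | – | $4a+2b$ | $2a+b$ |
| 3 | $a(t_1+t_2+t_3)+bt_1$ | $2a+b$ | $4a+2b$ | – | $2a+2b$ |
| 4 | $(2a+b)t_1$ | $2a+b$ | $4a+2b$ | $6a+3b$ | – |

The column minima are the values of
$$\xi=(a-\tfrac b2)\omega_1+\tfrac b2\omega_2=(a+\tfrac b2,\ a,\ \tfrac b2,\ 0).$$
If $S\ne\{4\}$, Lemma 7 gives $x\ge\xi$, using the component containing $\alpha_4$. If $S=\{4\}$, Proposition 5(b) says that the coordinates of $x$ satisfy $x_2\le x_3\le x_4\le0$. Then $x(H_4)\ge2x(H_1)\ge\xi(H_4)$, so again $x\ge\xi$.

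For $(a,b)=(2,2),(1,2),(1,4),(1,8)$ we have $\xi-\delta=0,\ 0,\ \frac12\alpha_2,\ \frac32\alpha_2$ respectively. So $x\ge\delta$ in these cases.

For $F_{4(4)}$, apply Proposition 6 with the roots $e_2+e_3,\ e_1\pm e_4$ when $j=1$, and $e_3+e_4,\ e_1\pm e_2$ when $j=2$. All the $n_i$ equal $5$. The first two rows become $(-,6,8,4)$ and $(3,-,8,4)$. The dominant vector $\delta=\omega_2$ has values $(3,6,8,4)$, so Lemma 7 applies.

**Passing from $\mu$ to $\nu(\pi)$.** We have shown that $\operatorname{Re}\mu\le\nu_{\mathfrak g}$. Write $\nu_{\mathfrak g}-\nu(\pi)=y^+-y^-$, where $y^\pm$ are nonnegative combinations of disjoint sets of simple roots. By (F1), $y^-$ involves only roots orthogonal to $\nu(\pi)$. Since $\nu_{\mathfrak g}$ is dominant,
$$0\le(\nu_{\mathfrak g},y^-)=(y^+,y^-)-\|y^-\|^2\le-\|y^-\|^2.$$
Thus $y^-=0$, which proves Theorem 1(a). ∎

## 6. Proof of Theorem 1(b)

The extremal representations are all known, and we only need to identify their parameters. Recall that a spherical representation with spherical function $\phi_\lambda$, where $\lambda$ is real and dominant, has $\nu=\lambda$.

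**1. Type $A_{n-1}$.** Induce unitarily the trivial representation of a Levi subgroup $L$ of type $A_{n-2}$, and take the spherical constituent. Its parameter is the dominant conjugate of $\rho_L$, which is $\nu_{\mathfrak g}$.

**2. Split groups of types $B,C,D,E,F$.** Here $\nu_{\mathfrak g}$ is half the neutral element of the subregular nilpotent orbit in the dual Lie algebra. The spherical representation with this parameter is unitary [B2, Mi]. In these cases Theorem 1 is a real analogue of the $p$-adic bound in [BCT].

**3. Complex groups not of type $A$.** Here $\nu_{\mathfrak g}/2$ is the infinitesimal character of the Joseph ideal [Jo]. The corresponding spherical minimal representation has parameter $\nu_{\mathfrak g}$ and is unitary [Du, B1, To].

**4. The remaining groups of types $C$ and $BC$.** If $G$ is Hermitian, take the scalar holomorphic representation at the first nonzero Wallach point $m/2$ [FK]. Since $m/2$ is an integer, it is defined on the linear group. Its lowest vector has coefficient $\prod_i(\cosh t_i)^{-m/2}$.

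For $Sp(p,n)$, restrict this representation from $SU(2p,2n)$. Its $K$-types become $S^k(\mathbb C^{2p})\otimes S^k(\mathbb C^{2n})$, $k\ge0$. There is a unique $K$-fixed line, and it therefore generates an irreducible representation. Its coefficient is $\prod_i(\cosh t_i)^{-2}$, which is the same formula with $m=4$.

In both cases (F2) gives $\nu(H_i)\ge\rho(H_i)-mi/2$ for all $i$. Dominance gives $\nu(H_n)\ge\nu(H_{n-1})$. Together these imply $\nu\ge\nu_{\mathfrak g}$.

**5. The algebras $\mathfrak{so}(n+k,n)$ with $k\ge3$.** Take the unitary representation $A_{\mathfrak q}(0)$ with Levi subgroup $SO(2)\times SO_0(n+k-2,n)$. Its parameter is the half sum of the positive restricted roots of that subgroup [VZ, Theorem 6.16]. This is $\rho-(1^n)$.

**6. The algebras $\mathfrak{so}(n+2,n)$, $G_{2(2)}$, $E_{6(2)}$, $E_{7(-5)}$ and $E_{8(-24)}$.** Take a unitary minimal representation [BZ, Vo, GW]. Let $\Lambda$ be its infinitesimal character and $\eta$ the highest weight of its lowest $K$-type. Let $v$ be the dominant conjugate of $\eta+2\rho_c$, where $\rho_c$ is the half sum of the positive roots of $K$. Let $\rho_{\rm abs}$ be the half sum of the positive roots of $\mathfrak g_{\mathbb C}$. Then
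$$\|\nu\|^2=\|\Lambda\|^2-\|\lambda_a\|^2,$$
where $\lambda_a$ is the projection of $v-\rho_{\rm abs}$ onto the dominant cone [SV; Do, §§1–2].

For $\mathfrak{so}(n+2,n)$ we have $\Lambda=(n-1,\dots,1,1,0)$, and the lowest $K$-type comes from the standard representation of $SO(n)$. The entries of $v$ are nonnegative and are termwise at most $n,n-1,\dots$. So $\lambda_a=0$ and $\|\nu\|=\|\nu_{\mathfrak g}\|$.

For the exceptional groups the data are as follows, with $v$ written in the basis of fundamental weights.

| $\mathfrak g$ | lowest $K$-type | $v$ | $\Vert\Lambda\Vert^2$ | $\Vert\lambda_a\Vert^2$ | $\Vert\nu\Vert^2$ |
|---|---|---|---|---|---|
| $G_{2(2)}$ | $S^2\mathbb C^2$ (short root $SU(2)$) | $[1,1]$ | $14/3$ | $0$ | $14/3$ |
| $E_{6(2)}$ | $S^2\mathbb C^2$ | $[1,1,1,1,1,1]$ | $42$ | $0$ | $42$ |
| $E_{7(-5)}$ | $S^4\mathbb C^2$ | $[0,2,2,0,2,0,2]$ | $231/2$ | $2$ | $227/2$ |
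| $E_{8(-24)}$ | $S^8\mathbb C^2$ | $[2,2,0,2,0,2,0,2]$ | $380$ | $37/2$ | $723/2$ |

In the last two rows, $\|v-\rho_{\rm abs}\|^2$ equals $7/2$ and $20$. The projection adds half the sum of the three mutually orthogonal simple roots on which $v$ vanishes, and this lowers the squared norm by $3/2$.

In each case $\|\nu\|=\|\nu_{\mathfrak g}\|$. By part (a) and (1), $\nu=\nu_{\mathfrak g}$. ∎

*Proof of Corollary 2.* For dominant $\lambda\le\lambda'$ one has $\phi_\lambda\le\phi_{\lambda'}$ [Co]. By Theorem 1 and (F2), the $K$-finite coefficients of every nontrivial irreducible unitary representation are therefore $O(\phi_{\nu_{\mathfrak g}})$.

The vector $\nu_{\mathfrak g}$ is Weyl conjugate to its negative. For such parameters, [Co, Theorem B] shows that this estimate holds with the constant stated in the corollary. By [Co, Theorem A], it then holds for any unitary representation all of whose weakly contained irreducibles satisfy it. By property (T), $\pi$ does not weakly contain the trivial representation, so the estimate holds for $\pi$. Optimality follows from Theorem 1(b) and (F2). ∎

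## 7. Nonlinear covers

**Theorem 8.** *Theorem 1(a) holds for every connected $G$ with finite center and real rank at least two, provided that $\delta$ is replaced by $\delta'$ for the following algebras.*

| $\mathfrak g$ | $\mathfrak{sp}(2n,\mathbb R)$ (as $C_n$, $n\ge2$) | $\mathfrak{so}(4,3)$ | $\mathfrak{so}(5,2)$ | $\mathfrak{so}(6,3)$ | $F_{4(4)}$ |
|---|---|---|---|---|---|
| $\delta'$ | $(\frac12,\dots,\frac12)$ | $(1,\frac12,0)$ | $(1,\frac12)$ | $(1,1,\frac12)$ | $(\frac32,1,\frac12,0)$ |

Outside this list the bound is sharp, by Theorem 1(b). We make no sharpness claim for the covers in the list.

*Proof.* Linearity was used only in Proposition 6. That proposition was needed only for $\mathfrak{sp}(2n,\mathbb R)$, $F_{4(4)}$, and $\mathfrak{so}(n+k,n)$ with $k=1,3$. Omitting it from §5 gives the listed values $\delta'$. For $\mathfrak{so}(n+k,n)$ it gives
$$x(H_i)\ge\min(i,\ n-2+k/2).\tag{9}$$

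It remains to treat $k=1,3$ and $n\ge4$. The universal cover is then a double cover of the linear spin group, and its kernel lies in the subgroup $Mp(2,\mathbb R)$ attached to each long root. We may assume that $\pi$ is genuine.

Apply Theorem 3 to the Levi subgroup with simple roots $\alpha_1,\alpha_3$. Every irreducible subquotient of $E_T$ is genuine, hence infinite-dimensional, on both $\mathfrak{sl}_2$ factors. By (F3), $\mathrm{WF}(E_T)$ contains $f=f_1+f_3$ with $0\ne f_i\in\mathfrak g_{\alpha_i}$.

The positive eigenspaces of $\operatorname{ad}H_n$ are $\mathbb R^n\otimes\mathbb R^k$ and $\Lambda^2\mathbb R^n$, with eigenvalues $1$ and $2$. The ranks of $\operatorname{ad}f$ on them are $2k$ and $2n-6$. Hence
$$x(H_n)\ge2n-6+k\ge\delta(H_n).$$
By (9), the only inequality still missing is $x(H_{n-1})\ge n-1$ when $k=1$. If $n\in S$, it follows from Proposition 5(a). Otherwise Proposition 5(b) gives $x(H_{n-1})\ge x(H_n)\ge n-1$. So $x\ge\delta$, and we conclude as in §5. ∎
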